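\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bA}{\mathbb A}
\newcommand{\bL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The exact Calder\'on--Zygmund range]{Singular minimizers and the exact Calder\'on--Zygmund range for higher order systems of $p(x)$--Laplace type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge3$, $m\ge1$, $p\ne2$ and $d_p=1+\min\{p,p'\}$. For every $0<a<(n-d_p)/p$ we find a constant positive definite tensor $G$ and a minimizer $u:\bR^n\to\bR^N$ of
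\[
\int\langle GD^mu,D^mu\rangle^{p/2}\,dx
\]
with $|D^mu|\approx|x|^{-a}$. For large $m$ the minimizer can be taken scalar. The bound on $a$ cannot be raised: for the corresponding systems with variable exponent, $|F|^{p(\cdot)}\in L^q_{loc}$ implies $|D^mu|^{p(\cdot)}\in L^q_{loc}$ whenever $1<q<n/(n-d_{p(x)})$ for all $x$. This determines the Calder\'on--Zygmund range of the class, up to its endpoint, for every order and every dimension $n\geq3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\bR^n$, $n\ge3$, be a bounded domain. We study weak solutions $u:\Omega\to\bR^N$ of
\begin{equation}\label{system}
\int_\Omega\langle A(x,D^mu),D^m\varphi\rangle\,dx=\int_\Omega\langle|F|^{p(x)-2}F,D^m\varphi\rangle\,dx,\qquad\varphi\in C_c^\infty(\Omega;\bR^N),
\end{equation}
and ask for which $q>1$
\begin{equation}\label{CZ}
|F|^{p(\cdot)}\in L^q_{loc}(\Omega)\quad\Longrightarrow\quad|D^mu|^{p(\cdot)}\in L^q_{loc}(\Omega).
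\end{equation}

For the $p$--Laplacian with $m=1$, every $q$ is admissible. This is due to Iwaniec \cite{I} and DiBenedetto and Manfredi \cite{DM}, and for variable exponents to Acerbi and Mingione \cite{AM}. For systems it rests on Uhlenbeck's gradient bound \cite{U}. For general elliptic systems \eqref{CZ} is known for $q<\frac n{n-2}+\delta$, where $\delta>0$ comes from Gehring's lemma and depends on the ellipticity constants. See Kristensen and Mingione \cite{KM} for $m=1$, and Habermann \cite{H} for higher order and $p(x)$ growth.

Some restriction on $q$ is needed in general. After Ne\v cas's singular minimizer \cite{Ne}, \v Sver\'ak and Yan \cite{SY} found minimizers of uniformly convex functionals with unbounded gradient for $n\ge3$. Further singular minimizers are due to Mooney and Savin \cite{MS} and, for scalar functionals of the Hessian with $n\geq 5$, to Bhattacharya and Skorobogatova \cite{BS}. In these examples the integrand is adapted to an explicit singular map. They do not identify the limiting exponent in \eqref{CZ}.

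We find the limiting exponent for the model vector fields
\begin{equation}\label{model}
A(x,z)=\bigl(\mu^2+\langle G(x)z,z\rangle\bigr)^{\frac{p(x)-2}2}G(x)z .
\end{equation}
Here the nonlinearity is exactly that of the $p(x)$--Laplacian, and only the Euclidean norm used to measure $D^mu$ is free. For $p\neq2$ the answer is
\begin{equation}\label{qstar}
q_*(p)=\frac n{n-d_p},\qquad d_p=1+\min\{p,p'\}\in(2,3],\qquad p'=\frac p{p-1},
\end{equation}
whatever the order $m$. The main work is to show that \eqref{CZ} fails above $q_*(p)$. In particular, a change of Euclidean norm destroys Uhlenbeck's theorem in dimension three for every $p\ne2$, however close to $2$.

The exponent $d_p$ is the order at which the form $\int|v|^{p-2}v\,(-\Delta)^{d/2}v\,dx$ stops being nonnegative. For $d<d_p$ its positivity gives an a priori estimate for the frozen system (Section \ref{sec:apriori}). For $d>d_p$ we turn one function on which the form is negative into a homogeneous field whose Fourier transform makes an obtuse angle with that of its stress at every frequency (Section \ref{sec:negative}). Adding components, we make the angle exactly right. The direction of the Fourier transform is then the symbol of an elliptic operator for which the field is a solution. Finally we perturb this symbol to a polynomial (Section \ref{sec:exact}).

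Several ideas are borrowed. For $d\le2$ the positivity of the form is the classical Stroock--Varopoulos inequality, and the corresponding question for differential operators of higher order was studied by Langer and Maz'ya \cite{LM}. The level crossing estimate \eqref{crossing} is in the spirit of Nguyen's nonlocal functionals \cite{Ng}. The use of oscillating extra components, and of an open convex cone of attainable data, is modelled on the isometric embedding theory of Nash \cite{Na} and Gromov and Rokhlin \cite{GR}. The passage from the frozen system to \eqref{CZ} follows \cite{AM,AM2,H}.

We do not decide the endpoint $q=q_*(p)$. Our tensors $G$ and target dimensions $N$ are not explicit, and an individual $G$ may admit a larger range. In particular we do not claim that $q_*(p)$ is optimal for $G=\mathrm{Id}$ and $m\geq2$.

\section{Notation and setting}

The derivative $D^mu$ takes values in $\bR^N\otimes\odot^m\bR^n$. In \eqref{model} we assume that $\mu\in[0,1]$ and that $G(x)$ is a symmetric positive definite operator on this space, continuous in $x$. The exponent satisfies
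\begin{equation}\label{expo}
1<\gamma_1\le p(x)\le\gamma_2<\infty,\qquad|p(x)-p(y)|\le\omega(|x-y|),\qquad\lim_{r\downarrow0}\omega(r)\log\tfrac1r=0 .
\end{equation}
A weak solution is a map $u\in W^{m,1}_{loc}$ with $|D^mu|^{p(\cdot)}\in L^1_{loc}$ that satisfies \eqref{system}. If $n=3$ we read $q_*(2)=\infty$.

Our main result is the following.

\begin{theorem}\label{thm:sing}
Let $n\ge3$, $p\in(1,\infty)\setminus\{2\}$ and $0<a<(n-d_p)/p$. For every $m\ge1$ there are $N\geq1$, a constant symmetric positive definite $G$, and a local minimizer $u\in W^{m,p}_{loc}(\bR^n;\bR^N)$ of
\begin{equation}\label{energy}
\int\langle GD^mu,D^mu\rangle^{p/2}\,dx
\end{equation}
such that $D^mu$ is homogeneous of degree $-a$, and is continuous and nowhere zero on $\bR^n\setminus\{0\}$. If $m\ge m_0(n,p,a)$, one can take $N=1$.
\end{theorem}

\begin{theorem}\label{thm:CZ}
Let $n\ge3$, $m\ge1$, $\mu\in[0,1]$, $1<q<\infty$, and assume \eqref{expo}.
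\begin{itemize}
\item[(a)] If $q<q_*(p(x))$ for all $x\in\Omega$, then \eqref{CZ} holds for all $N$, all $G$ and all weak solutions of \eqref{system}, \eqref{model}.
\item[(b)] Suppose that $p$ is H\"older continuous near $x_0\in\Omega$, that $p(x_0)\ne2$ and that $q>q_*(p(x_0))$. Then \eqref{CZ} fails for some $N$ and some constant $G$. One can take $N=1$ if $m$ is large, and $F=0$ if $p$ is constant and $\mu=0$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Let $n\geq3$ and $p\ne2$. If $n<mp+d_p$, all local minimizers of all functionals \eqref{energy} are locally H\"older continuous. If $n>mp+d_p$, some are not locally bounded.
\end{corollary}

\subsubsection*{Remarks on the notation}
We put $S_p(z)=|z|^{p-2}z$, so that $S_{p'}=S_p^{-1}$, and $|D|^d=(-\Delta)^{d/2}$. The unit sphere of $\bR^n$ is $\bS$. By $Q_r$ we mean a cube of side $2r$, and by $\lambda Q$ the concentric dilate of $Q$. Constants $c,C>0$ may vary from line to line. For vector valued functions $v,v'$ we write $v\oplus v'=(v,v')$.

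A smooth function $v$ with compact support, or on $\bS$, is called \emph{tame} if $|D^kv|\le C_{k,\delta}|v|^{1-\delta}$ for all $k$ and all $\delta\in(0,1)$. An example is $\exp(-1/(1-|x|^2))$ on the unit ball, extended by zero. For tame $v$ and $r>1$ the chain rule gives
\begin{equation}\label{tame}
|D^kS_r(v)|\le C|v|^{r-1-k\delta}\quad\text{on }\{v\neq0\}.
\end{equation}
Since $v$ vanishes to infinite order at its zeros, $S_r(v)$ is again smooth and tame.

\section{A priori estimates}\label{sec:apriori}

Let $P_t=e^{-t|D|^d}$. Its kernel has the form $t^{-n/d}k(t^{-1/d}x)$ with $k\in L^1\cap L^\infty$.

\begin{lemma}\label{lem:contr}
If $2<d<d_p$, then $P_t$ is a contraction on $L^p(\bR^n;\bR^K)$ for every $K$.
\end{lemma}

\begin{proof}
The case $p=2$ is clear, so by duality we may assume $p<2$ and $d<p+1$. Since $|z|^p$ is a multiple of the mean of $|z\cdot e|^p$ over unit vectors $e$, we may assume $K=1$. It suffices to prove
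\begin{equation}\label{diss}
\int S_p(v)|D|^dv\,dx\ge0\qquad\text{for }v\in C_c^\infty(\bR^n).
\end{equation}
Indeed \eqref{diss} extends to $W^{4,p}$ by density, and then $\frac d{dt}\|P_tv\|_p^p\le0$. As $|\xi|^d=c\int_\bS|\theta\cdot\xi|^d\,d\theta$, it is enough to prove \eqref{diss} on the real line.

Let $\kappa$ be the convolution of $(p-1)|k|^{p-2}$ with an even nonnegative mollifier. The Fourier transform of $|D|^{d-2}|k|^{p-2}$ is a positive multiple of $|\xi|^{d-1-p}$, and $-1<d-1-p<0$. Thus $|D|^{d-2}|k|^{p-2}=c|k|^{p-d}\geq0$, and therefore $|D|^{d-2}\kappa\ge0$. Put $\sigma=\int_0^v\kappa$. We show $\int\sigma|D|^dv\ge0$; removing the mollifier then gives \eqref{diss}.

For $\alpha\le\beta$ and $\delta\geq0$ let
\[
J_\delta(\alpha,\beta)=J_\delta(\beta,\alpha)=\iint_{\alpha<k<l<\beta,\ l-k>\delta}(\kappa(k)+\kappa(l))\,dk\,dl,
\]
and let
\[
I_\delta=\int_0^\infty\!\!\int_\bR\Bigl[\kappa(v(x))\,(h|v'(x)|-\delta)_+^2-J_\delta(v(x),v(x+h))\Bigr]\,dx\,\frac{dh}{h^{1+d}} .
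\]
The bracket is $O(\min\{h^2,h^3\})$ uniformly in $\delta$, and it vanishes unless $x$ or $x+h$ lies in the support of $v$. Since $2<d<3$, we get $I_\delta\to I_0$ as $\delta\to0$. Moreover $J_0(\alpha,\beta)=(\beta-\alpha)\int_\alpha^\beta\kappa$, so Plancherel's theorem gives $I_0=c\int\sigma|D|^dv$ with $c=\int_0^\infty(h^2-2+2\cos h)h^{-1-d}dh>0$.

Fix $k<l$. Consider the intervals $[s,t]$ with $\{v(s),v(t)\}=\{k,l\}$ and $k<v<l$ on $(s,t)$. Their interiors are disjoint. Let $E_{k,l}$ be the set of pairs $x<y$ such that $k$ and $l$ both lie between $v(x)$ and $v(y)$. For each such pair, $[x,y]$ contains one of these intervals. We have
\[
\int_{-\infty}^s\int_t^\infty\frac{dy\,dx}{(y-x)^{1+d}}=\frac{(t-s)^{1-d}}{d(d-1)},\qquad (l-k)^d\le(t-s)^{d-1}\int_s^t|v'|^d .
\]
Summing over the intervals,
\begin{equation}\label{crossing}
\iint_{E_{k,l}}\frac{dx\,dy}{(y-x)^{1+d}}\le\frac{(l-k)^{-d}}{d(d-1)}\int_{\{k<v<l\}}|v'|^d\,dx .
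\end{equation}
For $\delta>0$ we also have, pointwise in $x$,
\[
\int_0^\infty(h|v'|-\delta)_+^2\frac{dh}{h^{1+d}}=\frac{2|v'|^d\delta^{2-d}}{d(d-1)(d-2)}=\frac{2|v'|^d}{d(d-1)}\iint_{k<v<l,\ l-k>\delta}\frac{dk\,dl}{(l-k)^d}.
\]
Hence
\[
d(d-1)I_\delta\ge\int|v'|^d\iint_{k<v<l,\ l-k>\delta}\frac{2\kappa(v)-\kappa(k)-\kappa(l)}{(l-k)^d}\,dk\,dl\,dx .
\]
Since $\kappa$ is bounded and Lipschitz, the inner integral converges boundedly, as $\delta\to0$, to
\[
\frac1{d-1}\int_\bR\frac{\kappa(v)-\kappa(k)}{|v-k|^{d-1}}\,dk=c\,(|D|^{d-2}\kappa)(v)\ge0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:apriori}
Let $p$ and $G$ be constant, $2<d<d_p$ and $1<q<\frac n{n-d}$. Let $w\in W^{m,p}(2Q;\bR^N)$ solve \eqref{system}, \eqref{model} in $2Q$ with $F=0$, and put $V=(\mu,G^{1/2}D^mw)$. Then
\[
\Bigl(\fint_Q|V|^{pq}\,dx\Bigr)^{1/q}\le C\fint_{2Q}|V|^p\,dx .
\]
The constant is independent of $Q$ and $\mu$, and locally bounded in $(p,G)$.
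\end{lemma}

\begin{proof}
By scaling, and by homogeneity in $(\mu,w)$, we may assume $Q=Q_1$ and $\int_{Q_2}|V|^p=1$. After subtracting a polynomial, $\|w\|_{W^{m,p}(Q_2)}\le C$. Let $\sigma=S_p(V)$ and $\tau_hV=V(\cdot+h)-V$. The difference quotient estimate for such systems (see \cite[Lemma 3.1 and its proof]{H}) states that for small $h$
\[
\int_{Q_{3/2}}(|V(x)|+|V(x+h)|)^{p-2}|\tau_hV|^2\,dx\le C|h|^2 .
\]
If $p\le2$, H\"older's inequality gives $\|\tau_hV\|_{L^p(Q_{3/2})}\le C|h|$, and $S_p$ is H\"older continuous with exponent $p-1$. If $p>2$, the same reasoning applies to $(\sigma,p')$, since the integrand is comparable to the one formed with $(\sigma,p')$. In both cases there are $\alpha,\beta\in(0,1]$ with
\begin{equation}\label{ab}
\|\tau_hV\|_{L^p(Q_{3/2})}\le C|h|^\alpha,\qquad\|\tau_h\sigma\|_{L^{p'}(Q_{3/2})}\le C|h|^\beta,\qquad1+\alpha+\beta=d_p .
\end{equation}

Take a tame $\eta\ge0$ supported in $Q_{5/4}$ with $\eta\ge1$ on $Q_1$. Put $\tilde V=\eta V$ and $\tilde\sigma=S_p(\tilde V)=\eta^{p-1}\sigma$. With $\mathcal Lw=(0,G^{1/2}D^mw)$ we have $\tilde V=\mathcal L(\eta w)+r$, where $r$ involves only $\eta\mu$ and derivatives of $w$ of order less than $m$. Since $\mathcal L^*\sigma=0$, the distribution $\mathcal L^*\tilde\sigma$ is a sum of derivatives of order less than $m$ of smooth multiples of $\sigma$. Let $\Delta_j$, $j\ge0$, be inhomogeneous Littlewood--Paley projections. By \eqref{ab},
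\begin{align*}
\|\Delta_j(\eta w)\|_p&\le C2^{-j(m+\alpha)},&\|\Delta_j\mathcal L^*\tilde\sigma\|_{p'}&\le C2^{j(m-1-\beta)},\\
\|\Delta_jr\|_p&\le C2^{-j(1+\alpha)},&\|\Delta_j\tilde\sigma\|_{p'}&\le C2^{-j\beta}.
\end{align*}
From $1-P_t=\int_0^tP_s|D|^d\,ds$ we get $\|(1-P_t)\Delta_jf\|_p\le Ct2^{jd}\|\Delta_jf\|_p$. Therefore
\[
\int\tilde\sigma\cdot(1-P_t)\tilde V=\langle\mathcal L^*\tilde\sigma,(1-P_t)(\eta w)\rangle+\langle\tilde\sigma,(1-P_t)r\rangle\le Ct\sum_{j\geq0}2^{j(d-d_p)}\le Ct .
\]
Together with Lemma \ref{lem:contr} this yields
\[
\int\Bigl(|P_t\tilde V|^p-|\tilde V|^p-p\,\tilde\sigma\cdot(P_t\tilde V-\tilde V)\Bigr)dx\le Ct .
\]
The integrand is nonnegative, and it is at least $c|\tilde V|^p$ where $|P_t\tilde V|\le|\tilde V|/2$.

Put $g=|\tilde V|^p$ and suppose that $\|g\|_s\le C$, as is the case for $s=1$. Then $|P_t\tilde V|^p\le Ct^{-n/(ds)}$. Choosing $t$ to be a large multiple of $\lambda^{-ds/n}$, we obtain $\int_{\{g>\lambda\}}g\le C\lambda^{-ds/n}$. Hence $\|g\|_{s'}\le C$ for $1\leq s'<1+ds/n$. Finitely many steps reach any $q<n/(n-d)$.
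\end{proof}

\section{Homogeneous fields}\label{sec:hom}

In Sections \ref{sec:hom}--\ref{sec:exact} we fix $n,p,a$ as in Theorem \ref{thm:sing} and set
\[
b=(p-1)a,\qquad d=n-a-b .
\]
Then $a,b\in(0,n)$, $a\ne b$ and $d_p<d<n$. We also fix $\eps\in\{0,1\}$, which will be the parity of $m$. Let $H^s=H^s(\bS)$. The subscripts $\ev$ and $\eps$ indicate real functions with $f(-x)=f(x)$ and $f(-x)=(-1)^\eps f(x)$ respectively. Operators act componentwise on vector valued functions.

\subsection{The Fourier transform on the sphere}
For $0<s<n$ and a function $f$ on $\bS$ put $f_s(x)=|x|^{-s}f(x/|x|)$. On spherical harmonics of degree $k$ define
\[
T_sY_k=i^{k-\eps}\lambda_k(s)Y_k,\qquad\lambda_k(s)=2^{\frac n2-s}\,\frac{\Gamma(\frac{k+n-s}2)}{\Gamma(\frac{k+s}2)}=(1+k)^{\frac n2-s}\bigl(1+O(k^{-1})\bigr).
\]
Then $T_s:H^{r+n/2}\to H^{r+s}$ is an isomorphism for all $r$, and it commutes with rotations. On functions of parity $\eps$ it is real and symmetric, and $T_{n-s}=T_s^{-1}$. For such functions Bochner's formula \cite[Ch.~IV, \S4]{SW} for the unitary Fourier transform reads
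\begin{equation}\label{bochner}
\widehat{f_s}=(-i)^\eps(T_sf)_{n-s}\quad\text{in }\mathcal S'(\bR^n).
\end{equation}
Since $a+d=n-b$, it follows that
\begin{equation}\label{TT}
T_bT_af=(|D|^df_a)|_\bS\qquad\text{for }f\in C^\infty_\eps(\bS).
\end{equation}

For a matrix valued function $\bL$ and a vector valued function $y$ on $\bS$, set
\[
\cE(\bL,y)=\bL^{T}\,T_b\,S_p\bigl(T_a^{-1}(\bL y)\bigr).
\]
Recall that $H^s$ is an algebra for $s>(n-1)/2$. Thus $\cE$ is a smooth map $H^{2n}\times H^{n+a}\to H^{n+b}$ on the open set where $T_a^{-1}(\bL y)\in H^{3n/2}$ has no zeros. We always restrict $\cE$ to this set.

\begin{lemma}\label{lem:reduce}
Let $m\equiv\eps\pmod 2$, let $L:\bR^N\otimes\odot^m\bR^n\to\bR^K$ be linear and injective, and put $\bL(\xi)y=L(y\otimes\xi^{\otimes m})$. If $\cE(\bL,y)=0$ for some $y\in H^{n+a}_\ev(\bS;\bR^N)$, then the conclusion of Theorem \ref{thm:sing} holds with $G=L^TL$.
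\end{lemma}

\begin{proof}
Let $Z=(T_a^{-1}(y\otimes\xi^{\otimes m}))_a$. It is continuous and nonzero away from the origin, and it belongs to $L^p_{loc}$ because $ap<n$. By \eqref{bochner}, $DZ$ is a totally symmetric tensor in the sense of distributions. The Poincar\'e lemma gives $Z=D^mu$ with $u\in W^{m,p}_{loc}$.

The stress $\langle GZ,Z\rangle^{(p-2)/2}GZ=L^TS_p(LZ)$ is homogeneous of degree $-b$. By \eqref{bochner}, the contraction of its Fourier transform with $\xi^{\otimes m}$ is $(-i)^\eps|\xi|^{m+b-n}\cE(\bL,y)(\xi/|\xi|)=0$. So $u$ solves the Euler--Lagrange system on all of $\bR^n$. By convexity it is a local minimizer.
\end{proof}

\subsection{Symbols}\label{sec:symbols}
We use three standard results on classical pseudodifferential operators on a compact manifold: Egorov's theorem, G\aa rding's inequality (see \cite{T} for both), and the fact that the norm modulo compact operators of an operator of order zero is the maximum of the norm of its principal symbol \cite{Se}.

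Identify the unit cosphere bundle of $\bS$ with $\Sigma=\{(\xi,\zeta)\in\bS\times\bS:\xi\perp\zeta\}$. The operator $\mathsf K=(-\Delta_\bS+\frac{(n-2)^2}4)^{1/2}-\frac{n-2}2$ satisfies $\mathsf KY_k=kY_k$. We use the norms $\|f\|_{H^s}=\|(1+\mathsf K)^sf\|_2$. Up to an operator that is smoother by one derivative, $T_s$ equals $e^{i\pi(\mathsf K-\eps)/2}(1+\mathsf K)^{n/2-s}$. The geodesic starting at $(\xi,\zeta)$ reaches the point $\zeta$ at time $\pi/2$. So Egorov's theorem gives:
\begin{itemize}
\item[(S1)] If $W$ is smooth and $s,t\in(0,n)$, then $T_tWT_s^{-1}$ is a classical operator of order $s-t$ with principal symbol $W(\zeta)$ on $\Sigma$, plus an operator mapping $H^r$ to $H^{r+t-s+1}$ for all $r$.
\end{itemize}

Say that $P:H^r\to H^{r'}$ \emph{has symbol} $\pi\in C(\Sigma)$ if it is a norm limit of compact perturbations of classical operators of order $r-r'$ whose principal symbols converge uniformly to $\pi$. Symbols respect sums and compositions. Let $W\in H^r$ with $r>(n-1)/2$. By approximation, multiplication by $W$ on $H^r$ has symbol $W(\xi)$, and $T_tWT_s^{-1}:H^{r+s-n/2}\to H^{r+t-n/2}$ has symbol $W(\zeta)$. Moreover:
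\begin{itemize}
\item[(S2)] If $P$ has a matrix symbol that is surjective at every point of $\Sigma$, then its range is closed and has finite codimension.
\end{itemize}
Indeed, quantizing a smooth approximate right inverse of the symbol gives an operator $P'$ such that $PP'-\mathrm{Id}$ has norm less than one modulo compact operators. We will apply (S2) to real operators that respect the splitting by parity. The conclusion then holds for each parity separately.

\section{A field with negative correlation}\label{sec:negative}

\begin{lemma}\label{lem:profile}
There is a tame $\phi:\bR^{n-1}\to\bR^2$, supported in the closed unit ball, with $\int S_p(\phi)\cdot|D|^d\phi<0$.
\end{lemma}

\begin{proof}
Let $r=\min\{p,p'\}<2$, so that $d>r+1$. On $\bR\setminus\{0\}$ the Fourier transform of $S_r(y)$ is a nonzero multiple of $\sgn(\xi)|\xi|^{-r}$. Hence there is $\zeta\in C_c^\infty(\bR)$ with $\int S_r(y)|D|^d\zeta\,dy<0$. The integral converges because $|D|^d\zeta=O(|y|^{-1-d})$. Replacing $\zeta$ by a small positive multiple, we obtain
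\[
I:=\int S_r(y+\zeta(y))\,|D|^d\zeta\,dy<0 .
\]
Take $g_0\in C_c^\infty(\bR)$ with $g_0(x)=x$ near $0$, and put $g=g_0+\delta\zeta(\cdot/\delta)$. By dominated convergence,
\[
\int S_r(g)|D|^dg=O(1)+\delta^{r+1-d}(I+o(1))\qquad(\delta\to0).
\]
Fix $\delta$ so that this is negative.

Let $0\ne\chi\in C_c^\infty(\bR^{n-2})$ and $g_R(x)=g(x_1)\chi(x''/R)$. By Plancherel's theorem,
\[
R^{2-n}\int S_r(g_R)|D|^dg_R\to\|\chi\|_r^r\int S_r(g)|D|^dg<0\qquad(R\to\infty).
\]
Take $R$ large and dilate $g_R$ so that its support lies in $B_{1/2}$. Append a small positive multiple of $\exp(-1/(1-|x|^2))$ as a second component. This gives a tame $\phi_0$ with $\int S_r(\phi_0)\cdot|D|^d\phi_0<0$. If $p=r$, take $\phi=\phi_0$. Otherwise take $\phi=S_r(\phi_0)$, so that $S_p(\phi)=\phi_0$, and use the symmetry of $|D|^d$.
\end{proof}

\begin{lemma}\label{lem:negative}
There is a nowhere vanishing $v_*\in C^\infty_\eps(\bS;\bR^K)$, for some $K$, such that
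\[
h_*:=T_av_*\cdot T_bS_p(v_*)<0\quad\text{everywhere on }\bS .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: one thin cone.} For small $\rho>0$ let
\[
v_\rho(x)=(\sgn x_n)^\eps|x_n|^{-a}\phi\Bigl(\frac{x'}{\rho x_n}\Bigr).
\]
This field is supported in $\{|x'|\le\rho|x_n|\}$. The field $S_p(v_\rho)$ has the same form, with $(b,S_p(\phi))$ in place of $(a,\phi)$. We use the same letters for the restrictions to $\bS$ and put $h=T_av_\rho\cdot T_bS_p(v_\rho)$.

As $\rho\to0$, the functions $f^\rho(y)=v_\rho(e_n+\rho y)$ converge to $\phi(y')$ in $C^\infty_{loc}$. They also satisfy $\int_{|y|>R}|f^\rho||y|^{-n-d}dy\le C(R^{-d}+\rho^d)$. Off the diagonal the kernel of $|D|^d$ is a multiple of $|x-y|^{-n-d}$, so $|D|^df^\rho\to(|D|^d\phi)(y')$ locally uniformly. By \eqref{TT},
\begin{equation}\label{mean}
\int_\bS h=\int_\bS S_p(v_\rho)\cdot|D|^dv_\rho=2\rho^{n-1-d}\Bigl(\int S_p(\phi)\cdot|D|^d\phi+o(1)\Bigr).
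\end{equation}

Next we claim that
\begin{equation}\label{decay}
|T_av_\rho(\xi)|=|\widehat{v_\rho}(\xi)|\le C\rho^{n-1}(\rho+|\xi_n|)^{a-n},\qquad\xi\in\bS .
\end{equation}
Split $v_\rho$ smoothly at $|x|\approx1/\rho$. The inner part has $L^1$ norm at most $C\rho^{a-1}$. The $n$-th derivatives of the outer part are bounded by $C(\rho|x|)^{-n}|x|^{-a}$ on the cone, so their $L^1$ norm is also at most $C\rho^{a-1}$. This proves \eqref{decay} for $|\xi_n|\le2\rho$. If $|\xi_n|>2\rho$, then $|\theta\cdot\xi|\ge c|\xi_n|$ for all $\theta\in\bS$ in the support of $v_\rho$. Integrating radially first gives $|\widehat{v_\rho}(\xi)|\le C\int_\bS|v_\rho(\theta)||\theta\cdot\xi|^{a-n}d\theta$, and \eqref{decay} follows.

The same estimate holds for $T_bS_p(v_\rho)$ with $b$ in place of $a$. Hence $|h|\le C\rho^{n-2-d}(1+|\xi_n|/\rho)^{-n-d}$. Multiplying $v_\rho$ by a positive constant and using \eqref{mean}, we arrange that
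\begin{equation}\label{norm}
|h(\xi)|\le H(\xi_n):=(1+|\xi_n|/\rho)^{-2},\qquad\fint_\bS h\le-c_0\rho,\qquad\fint_\bS H\le C\rho,
\end{equation}
with $c_0,C>0$ independent of $\rho$.

\emph{Step 2: random rotations.} Let $J=\lceil\rho^{-3/2}\rceil$ and $\Lambda=J\rho$. Take independent Haar distributed rotations $R_1,\dots,R_J$ and put $\theta_j=R_je_n$. Call $j$ \emph{bad} if $\min_\pm|\theta_j\pm\theta_i|\le3\rho$ for some $i<j$, and \emph{good} otherwise. Fix $\xi\in\bS$ and set
\[
h_j=h(R_j^{-1}\xi),\qquad H_j=H(\theta_j\cdot\xi),\qquad X_j=H_j\mathbf 1_{\{j\text{ bad}\}} .
\]
By \eqref{norm}, $\mathbb Ee^{\tau h_j}\le1-\tau c_0\rho+C\tau^2\rho$ for $0<\tau\le1$, and $\mathbb Ee^{H_j}\le1+C\rho$. Fix a small $\tau$ and apply Markov's inequality. Outside an event of probability at most $2e^{-c\Lambda}$ we get
\[
\sum_jh_j\le-\tfrac12c_0\Lambda,\qquad\sum_jH_j\le C\Lambda .
\]

If $\min_\pm|\theta_j\pm\theta_i|\le3\rho$, then $H_j\le16H_i$. Therefore
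\[
\bar X_j:=\mathbb E[X_j\,|\,R_1,\dots,R_{j-1}]\le C\rho^{n-1}\sum_{i<j}H_i .
\]
Since $e^x\le1+2x$ on $[0,1]$, we have $\mathbb E\exp\sum_j(X_j-2\bar X_j)\le1$. So, outside a further event of probability at most $e^{-c_0\Lambda/8}$,
\[
\sum_jX_j\le CJ\rho^{n-1}\Lambda+\tfrac18c_0\Lambda\le\tfrac14c_0\Lambda .
\]
The last inequality holds for small $\rho$ because $n\ge3$. Thus, with probability at least $1-3e^{-c\Lambda}$,
\begin{equation}\label{goodsum}
\sum_{j\text{ good}}h(R_j^{-1}\xi)\le-\tfrac14c_0\Lambda .
\end{equation}
By Sobolev embedding, the Lipschitz constant in $\xi$ of the left side is at most a fixed power of $1/\rho$. Since $\Lambda\ge\rho^{-1/2}$, we can take a union bound over a net whose cardinality is a power of $1/\rho$. For small $\rho$ this gives rotations for which the left side of \eqref{goodsum} is negative on all of $\bS$.

\emph{Step 3.} Let $v=\bigoplus_{j\text{ good}}v_\rho\circ R_j^{-1}$. The summands have disjoint supports in $\bS$, so $T_av\cdot T_bS_p(v)$ is the left side of \eqref{goodsum}. Let $g=1$ if $\eps=0$ and $g(x)=x$ if $\eps=1$. The functions $v\oplus\delta g$, $0<\delta\leq1$, have no zeros and are tame uniformly in $\delta$. By \eqref{tame}, $S_p(v\oplus\delta g)\to S_p(v)\oplus0$ in $C^\infty$ as $\delta\to0$. Take $v_*=v\oplus\delta g$ with $\delta$ small.
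\end{proof}

\section{Exact solutions on the sphere}\label{sec:exact}

We now keep the length of the field fixed, which makes the problem quadratic. Put $U=|v_*|^2$ and $\vartheta=U^{(p-2)/2}$. Both are smooth, even and positive. For $v\in H^{5n/2}_\eps(\bS;\bR^K)$, with $K$ arbitrary, define
\[
\Psi(v)=\bigl(|v|^2,\ T_av\cdot T_b(\vartheta v)\bigr)\in X:=H^{5n/2}_\ev\times H_\ev^{2n+\min\{a,b\}} .
\]
Then
\begin{equation}\label{add}
\Psi(tv\oplus t'v')=t^2\Psi(v)+t'^2\Psi(v'),\qquad\Psi(v_*)=(U,h_*).
\end{equation}
Our aim is to solve $\Psi(v)=(U,0)$.

\begin{lemma}\label{lem:osc}
For every positive $h\in C_\ev^\infty(\bS)$ there are smooth $v_k$ with $\Psi(v_k)\to(0,h)$ in $X$.
\end{lemma}

\begin{proof}
Give $\bS$ the normalized measure. For $k\equiv\eps\pmod2$ let $Y_1,\dots,Y_{n_k}$ be a real orthonormal basis of the spherical harmonics of degree $k$, so that $\sum_jY_j^2=n_k$. Put $c_k^2=k^{b-a}/n_k$ and $B=T_b\vartheta T_a^{-1}$. For $\chi\in C^\infty_\ev$ let $v_k=c_k\bigoplus_jT_a^{-1}(\chi Y_j)$. Then
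\[
\Psi(v_k)=(|v_k|^2,e_k[\chi]),\qquad e_k[\chi]=c_k^2\sum_j\chi Y_j\,B(\chi Y_j).
\]
For every $s$, commuting $\chi$ with $(1+\mathsf K)^s$ gives
\begin{equation}\label{chiY}
\|\chi Y_j\|_{H^s}=k^s\bigl(\|\chi Y_j\|_2+O(k^{-1})\bigr).
\end{equation}
Hence $\||v_k|^2\|_1\le Ck^{a+b-n}=Ck^{-d}$ and $\|e_k[\chi]\|_1\le C$.

Apply a rotation vector field to either sum. It commutes with $T_a$ and $T_b$, and it acts on $(Y_j)$ by an antisymmetric matrix. So the terms in which it falls on a $Y_j$ cancel, and only $\chi$ and $\vartheta$ are differentiated. The two $L^1$ bounds therefore hold for derivatives of all orders. Thus $|v_k|^2\to0$ in $C^\infty$, and $e_k[\chi]$ is bounded in $C^\infty$.

Pass to a subsequence along which $e_k[1]\to\bar\vartheta$ in $C^\infty$. By (S1), $\|[B,\chi]Y_j\|_2\le Ck^{a-b-1}$, so $\|e_k[\chi]-\chi^2e_k[1]\|_1\le C/k$. Hence $e_k[\chi]\to\chi^2\bar\vartheta$ in $C^\infty$ for every $\chi$. The principal symbol of $B$ is positive, and G\aa rding's inequality gives
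\[
\langle f,Bf\rangle\ge c\|f\|^2_{H^{(a-b)/2}}-C\|f\|^2_{H^{(a-b-1)/2}} .
\]
With \eqref{chiY} this yields $\int\chi^2\bar\vartheta\ge c\int\chi^2$ for all even $\chi$. So $\bar\vartheta\ge c$, and we may take $\chi=(h/\bar\vartheta)^{1/2}$.
\end{proof}

Call $v$ \emph{regular} if $T_av$ has no zeros and the derivative $D\Psi(v)$ maps onto $X$. Regularity is an open condition. It is preserved by nonzero scalar multiples and by appending arbitrary components.

\begin{lemma}\label{lem:regular}
There is a regular $v$.
\end{lemma}

\begin{proof}
Let $v$ be smooth. We have
\[
D\Psi(v)\varphi=\bigl(2v\cdot\varphi,\ T_b(\vartheta v)\cdot T_a\varphi+T_av\cdot T_b(\vartheta\varphi)\bigr).
\]
If $a<b$, the last term is compact. Substitute $\varphi=T_a^{-1}\varphi'$ and apply $T_a$ to the first component. The resulting operator has a symbol with the two rows $2v(\zeta)$ and $T_b(\vartheta v)(\xi)$. If $a>b$, the term containing $T_a\varphi$ is compact. Substitute $\varphi=\vartheta^{-1}T_b^{-1}\varphi'$ and apply $T_b$ to the first component. The rows are now $2(v/\vartheta)(\zeta)$ and $T_av(\xi)$.

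For $(\xi,\zeta)\in\Sigma$ and $s\in\{a,b\}$, the functionals $f\mapsto f(\zeta)$ and $f\mapsto T_sf(\xi)$ on $C^\infty_\eps$ are linearly independent. Indeed the second is nonzero and invariant under the rotations fixing $\xi$, while the first is not invariant, as $n\ge3$. So a suitable $v$ with two components makes the rows independent near a given point of $\Sigma$. By compactness, a finite direct sum $v$ makes them independent everywhere. By (S2), $D\Psi(v)$ then has closed range of finite codimension.

Suppose that $(\ell_1,\ell_2)\in X^*$ annihilates the range of $D\Psi(v')$ for every smooth $v'$. Then it annihilates $\Psi(v')=\frac12D\Psi(v')v'$. Lemma \ref{lem:osc} gives $\ell_2=0$. Every positive smooth even function has the form $|v'|^2$, so $\ell_1=0$ as well. Hence appending finitely many components to $v$ makes $D\Psi(v)$ surjective. Finally append $v_*$; the function $T_av_*$ has no zeros because $h_*<0$.
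\end{proof}

\begin{lemma}\label{lem:exact}
There is a regular $v$ with $\Psi(v)=(U,0)$.
\end{lemma}

\begin{proof}
Let $\cC=\{\Psi(v):v\text{ regular}\}$. By Lemma \ref{lem:regular}, the submersion theorem and \eqref{add}, $\cC$ is a nonempty open convex cone whose closure contains all values of $\Psi$. Suppose that $(U,0)\notin\cC$. The Hahn--Banach theorem gives $\ell=(\ell_1,\ell_2)\ne0$ in $X^*$ with $\ell\ge0$ on $\overline\cC$ and $\ell_1(U)\le0$.

By Lemma \ref{lem:osc}, $\ell_2$ is nonnegative on positive smooth functions. Moreover
\[
0\le\ell(\Psi(v_*))=\ell_1(U)+\ell_2(h_*)\le\ell_2(h_*).
\]
As $h_*$ is strictly negative, this forces $\ell_2=0$. Then $\ell_1$ is nonnegative on positive smooth functions, and $\ell_1(U)\le0$ forces $\ell_1=0$. This is a contradiction.
\end{proof}

Let $K$ be the number of components of this $v$. For $M\equiv\eps\pmod2$ let $\cP_M$ be the space of restrictions to $\bS$ of homogeneous polynomials $\bR^n\to\bR^K$ of degree $M$. These spaces increase with $M$, and their union is dense in $H^{2n}_\eps(\bS;\bR^K)$. We regard their elements as matrices with one column.

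\begin{lemma}\label{lem:poly}
For all large $M\equiv\eps\pmod2$, the map $\cE:\cP_M\times H^{n+a}_\ev\to H^{n+b}_\ev$ has a zero $(\bA_1,f_1)$ at which its derivative is surjective.
\end{lemma}

\begin{proof}
Take $v$ from Lemma \ref{lem:exact} and put $\bA_0=T_av\in H_\eps^{2n}$. Since $|v|^2=U$, we have $S_p(v)=\vartheta v$, and so $\cE(\bA_0,1)=0$. The derivative of $\cE$ in its second argument at this point is
\[
f\mapsto\bA_0\cdot T_b\bigl(DS_p(v)\,T_a^{-1}(\bA_0f)\bigr).
\]
Its symbol is $\langle DS_p(v(\zeta))\bA_0(\xi),\bA_0(\xi)\rangle$, which is positive. By (S2) its range is closed and has finite codimension.

The derivative in the first argument has dense range. To see this, let $h\in C^\infty_\ev$ and choose $\varphi$ with $D\Psi(v)\varphi=(0,h)$. Then $v\cdot\varphi=0$, so $DS_p(v)\varphi=\vartheta\varphi$. Hence the derivative of $\cE$ in the direction $(T_a\varphi,0)$ equals $h$.

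It follows that $D\cE(\bA_0,1)$ maps $\cP_{M_0}\times H^{n+a}_\ev$ onto $H_\ev^{n+b}$ for some $M_0$. By the implicit function theorem, for every $\bA'$ close to $\bA_0$ in $H^{2n}_\eps$ there are a small $\bA''\in\cP_{M_0}$ and $f_1$ close to $1$ with $\cE(\bA'+\bA'',f_1)=0$. Surjectivity on $\cP_{M_0}\times H^{n+a}_\ev$ persists at this nearby point. Choose $\bA'$ to be a polynomial and put $\bA_1=\bA'+\bA''$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm:sing}}
Choose $\eps\equiv m\pmod2$.

\subsubsection*{Scalar minimizers of high order}
Suppose that $m$ is so large that Lemma \ref{lem:poly} applies with $M=m$. For $\bA\in\cP_m$ and $t\in\bR$ put $\bL_{t,\bA}(\xi)=(\bA(\xi),t\xi^{\otimes m})$. The expression $\cE(\bL_{t,\bA},f)$ is smooth in $(t,\bA,f)$ and equals $\cE(\bA,f)$ at $t=0$. By Lemma \ref{lem:poly} and the implicit function theorem, it has a zero with $t\ne0$. The corresponding map $L$ is injective, and Lemma \ref{lem:reduce} applies with $N=1$.

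\subsubsection*{Systems of prescribed order}
Now let $m\ge1$ be arbitrary. Take $M=(2l+1)m$ with $l$ so large that Lemma \ref{lem:poly} applies. We lower the order by introducing auxiliary unknowns.

Let $E$ be the exterior algebra of $\bR^n$, and let $\gamma(\xi)$ be the sum of exterior and interior multiplication by $\xi$. It is linear in $\xi$, and $\gamma(\xi)^2=|\xi|^2\mathrm{Id}$. Fix a unit vector $e\in E$. The target space $\bR^N$ consists of the vectors
\[
y=(y_0,\dots,y_{2l}),\qquad y_0\in\bR e,\qquad y_j\in E\otimes(\bR^n)^{\otimes jm}\quad(j\geq1).
\]
Define a homogeneous symbol of degree $m$ by
\[
\mathbb B(\xi)y=\bigl(\gamma(\xi)^my_j-y_{j-1}\otimes\xi^{\otimes m}\bigr)_{j=1}^{2l}.
\]
For $\xi\in\bS$ the map $y\mapsto(y_0,\mathbb B(\xi)y)$ is triangular and bijective. If $\mathbb B(\xi)y=0$, then $y_{2l}=y_0\otimes\xi^{\otimes2lm}$.

For $\bA\in\cP_M$ write $\bA(\xi)=\tilde\bA\,\xi^{\otimes M}$ with a symmetric coefficient tensor $\tilde\bA$. Put $\mathbb C_\bA(\xi)y=\tilde\bA(\langle e,y_{2l}\rangle\otimes\xi^{\otimes m})$, where the inner product is taken in $E$. Then $\mathbb C_\bA y=\bA f$ whenever $\mathbb By=0$ and $y_0=fe$. For $t\ne0$ let
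\[
\bL_{t,\bA}(\xi)y=\bigl(\mathbb C_\bA(\xi)y,\ t^{-1}\mathbb B(\xi)y,\ t\,y\otimes\xi^{\otimes m}\bigr).
\]
This has the form $L(y\otimes\xi^{\otimes m})$ with $L$ injective.

Define $y=R_t(\xi)(f,g)$ by $y_0=fe$ and $\mathbb B(\xi)y=tg$. The matrix $R_t$ is polynomial in $(t,\xi)$ and invertible for $t\ne0$. If $f$ is even and $g$ has parity $\eps$, then $y$ is even. The product $\bL_{t,\bA}R_t$ extends polynomially to $t=0$, where it is the map $(f,g)\mapsto(\bA f,g,0)$. Consider
\[
\Phi_t(\bA,f,g)=\cE\bigl(\bL_{t,\bA}R_t,(f,g)\bigr),
\]
which maps $\cP_M\times H^{n+a}_\ev\times H^{n+a}_\eps$ to $H^{n+b}_\ev\times H^{n+b}_\eps$.

We have $\Phi_0(\bA_1,f_1,0)=0$. Put $v_1=T_a^{-1}(\bA_1f_1)$. Then $DS_p(v_1\oplus0)=DS_p(v_1)\oplus|v_1|^{p-2}\mathrm{Id}$, so the derivative of $\Phi_0$ at this zero is block diagonal. Its first block is the surjection of Lemma \ref{lem:poly}. Its second block is the isomorphism $T_b|v_1|^{p-2}T_a^{-1}$. By the implicit function theorem, $\Phi_t$ has a zero for some $t\ne0$. Since
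\[
\Phi_t(\bA,f,g)=R_t^T\,\cE\bigl(\bL_{t,\bA},R_t(f,g)\bigr),
\]
Lemma \ref{lem:reduce} completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:CZ}(b)}
Assume $x_0=0$ and put $p_0=p(0)$ and $a=n/(p_0q)$. The hypothesis on $q$ says that $a<(n-d_{p_0})/p_0$. Take $G$ and $u$ from Theorem \ref{thm:sing}, and define $F$ by
\[
S_{p(x)}(F)=A(x,D^mu)-\langle GD^mu,D^mu\rangle^{\frac{p_0-2}2}GD^mu .
\]
Then \eqref{system} holds, and $F$ is locally bounded away from $0$. Near $0$ we have $|x|^{p(x)-p_0}\approx1$, and the right side is $O(|x|^{\delta-a(p_0-1)})$ for some $\delta>0$. Therefore
\[
|F|^{p(x)}\le C|x|^{\delta-n/q},\qquad|D^mu|^{p(x)}\approx|x|^{-n/q}
\]
near $0$, and \eqref{CZ} fails.\qed

\subsection{Proof of Theorem \ref{thm:CZ}(a)}
We work in a small cube $Q_{2R}\Subset\Omega$ centred at a given point $x_0$. Fix $d\in(2,d_{p(x_0)})$ and $q_1$ with $q<q_1<n/(n-d)$. For small $R$ we have $d<\inf_{Q_{2R}}d_{p(x)}$. Put $g=1+|D^mu|^{p(x)}$ and $f=1+|F|^{p(x)}$.

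\subsubsection*{Higher integrability}
We use \cite[Lemma 8.1]{H} (see \cite{AM} for $m=1$), which requires only \eqref{expo} and the growth and coercivity of $A$. It provides $\varsigma\in(0,q-1)$ and $C$ such that, if $R$ is small and $4Q\subset Q_{2R}$,
\begin{equation}\label{gehring}
\Bigl(\fint_{2Q}g^{1+\varsigma}\Bigr)^{\frac1{1+\varsigma}}\le C\Lambda,\qquad\Lambda:=\fint_{4Q}g+\Bigl(\fint_{4Q}f^{1+\varsigma}\Bigr)^{\frac1{1+\varsigma}} .
\end{equation}

\subsubsection*{Comparison estimate}
Let $p_2=p(x_2)$ be the maximum of $p$ on $\overline{2Q}$. Put $A_0=A(x_2,\cdot)$ and $\tau=\Lambda^{1/p_2}$. Below, $o(1)$ refers to $R\to0$ and is uniform in $Q$.

Since $1\le\Lambda\le C|Q|^{-1}$, condition \eqref{expo} gives $\tau^{p(x)-p_2}=1+o(1)$ on $2Q$. Hence $\tau^{1-p_2}|A(x,\tau z)-A_0(\tau z)|$ is $o(1)$ for bounded $z$, and it is at most $C(1+|z|)^{p_2-1}$ for all $z$. For small $R$ we have $p_2(1+\varsigma/2)\le p(x)(1+\varsigma)$. So \eqref{gehring} bounds the mean of $|D^mu/\tau|^{p_2(1+\varsigma/2)}$ over $2Q$. By uniform integrability,
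\[
\fint_{2Q}|D^mu|^{p_2}\le C\Lambda,\qquad\fint_{2Q}|A(x,D^mu)-A_0(D^mu)|^{p_2'}\le o(1)\Lambda .
\]
Also $|F|^{(p(x)-1)p_2'}\le f$.

Let $w\in u+W_0^{m,p_2}(2Q;\bR^N)$ solve the system with vector field $A_0$ and zero right hand side. By minimality, $\fint_{2Q}|D^mw|^{p_2}\le C\Lambda$. The usual monotonicity inequality for $A_0$ gives $g\le g_1+g_2$, where
\[
g_1=C(1+|D^mw|^{p_2}),\qquad g_2=C\langle A_0(D^mu)-A_0(D^mw),D^mu-D^mw\rangle .
\]
Testing both systems with $u-w$ yields
\[
\fint_{2Q}g_2\le C\Bigl(o(1)\Lambda+\fint_{2Q}f\Bigr)^{1/p_2'}\Lambda^{1/p_2}.
\]
Let $\mathcal M$ be the uncentred maximal operator over cubes, and put $\tilde f=(\mathcal M(f^{1+\varsigma}\mathbf 1_{Q_{2R}}))^{1/(1+\varsigma)}\in L^q$. Given $\theta>0$, choose $R$ small and $\kappa\geq1$ large, and put $k=g+\kappa\tilde f$. Lemma \ref{lem:apriori} and the last estimate show that
\begin{equation}\label{split}
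\Bigl(\fint_Qg_1^{q_1}\Bigr)^{1/q_1}\le C\fint_{4Q}k,\qquad\fint_Qg_2\le\theta\fint_{4Q}k
\end{equation}
whenever $4Q\subset Q_{2R}$. The constant $C$ does not depend on $\theta$.

\subsubsection*{Estimate on level sets}
Let $R\le s<s'\le2R$ and $\lambda>\lambda_0:=C(n)(R/(s'-s))^n\fint_{Q_{2R}}k$. The exit time argument and Vitali's lemma give disjoint cubes $Q^i$ with
\[
20Q^i\subset Q_{s'},\qquad\fint_{Q^i}k=\lambda,\qquad\fint_{20Q^i}k\le\lambda,
\]
such that the cubes $5Q^i$ cover almost all of $Q_s\cap\{g>\lambda\}$. Apply \eqref{split} to each $5Q^i$. For $T>1$ we have $g\le2g_2+2g_1\mathbf 1_{\{g_1>T\lambda/2\}}$ on $\{g>T\lambda\}$. Hence
\begin{align*}
\int_{Q_s\cap\{g>T\lambda\}}g&\le C(\theta+T^{1-q_1})\sum_i\lambda|Q^i|\\
&\le C(\theta+T^{1-q_1})\Bigl(\int_{Q_{s'}\cap\{g>\lambda/4\}}g+\int_{Q_{s'}\cap\{\kappa\tilde f>\lambda/4\}}\kappa\tilde f\Bigr).
\end{align*}
Put $\psi_j(s)=\int_{Q_s}g\min\{g,j\}^{q-1}$, which is finite. Multiply by $\lambda^{q-2}$ and integrate over $\lambda_0<\lambda<j/T$. This gives
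\[
\psi_j(s)\le C(\theta T^{q-1}+T^{q-q_1})\,\psi_j(s')+C'(s'-s)^{-n(q-1)}+C',
\]
where $C$ is independent of $T$ and $\theta$, and $C'$ is independent of $j,s,s'$. Choose first $T$ and then $\theta$ so that the coefficient of $\psi_j(s')$ is at most $1/2$. The iteration lemma \cite[Lemma 6.1]{G} bounds $\psi_j(R)$ independently of $j$. Hence $g\in L^q(Q_R)$.\qed

\subsection{Proof of Corollary \ref{cor}}
If $n<mp+d_p$, there is $q\in(1,q_*(p))$ with $mpq>n$. Theorem \ref{thm:CZ}(a) and Sobolev embedding give H\"older continuity.

If $n>mp+d_p$, apply Theorem \ref{thm:sing} with some $a>m$. The maps $r^{a-m}u(r\,\cdot)$ all have the same nonzero $m$-th derivative. If $u$ were bounded near the origin, they would tend to zero locally uniformly as $r\to0$, which is impossible.\qed

\end{document}
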